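\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\ft}{\mathfrak t}
\newcommand{\bt}{\mathbf t}
\newcommand{\cL}{\mathcal L}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Ancient solutions on four-manifolds]{The topology of ancient solutions to the Ricci flow on simply connected four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to homeomorphism, the closed simply connected four-manifolds on which the Ricci flow has a non-static ancient solution. They are exactly those which are not spin or have zero signature. To prove this we construct ancient solutions on every connected sum of copies of $\CP$, $\CPb$ and $S^2\times S^2$. In particular, the Hitchin--Thorpe inequality fails for ancient solutions, by an arbitrarily large amount. The solutions are of type II and emerge from a flat cylinder $\R^2\times T^2$.
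\end{abstract}

\maketitle

\section{Introduction}

Let $g(t)$, $-\infty<t<t_*$, be an ancient solution of the Ricci flow
\begin{equation}\label{eq-rf}
\partial_t g=-2\Ric
\end{equation}
on a closed connected manifold $M$. By the maximum principle, either $g(t)$ is a fixed Ricci flat metric, or its scalar curvature $R$ is positive everywhere. In the second case we call the solution \emph{non-static}.

Daskalopoulos, Hamilton and \v{S}e\v{s}um \cite{DHS} proved that the ancient solutions on $S^2$ are the contracting spheres and the King--Rosenau solutions. In dimension three, ancient solutions have nonnegative sectional curvature \cite{Ch}, which settles their topology, and the compact noncollapsed ones are classified in \cite{BDS}. In dimension four even the list of underlying manifolds has been unknown, as Deruelle and Ozuch point out in \cite[\S1.1]{DO}.

\begin{defn}
A \emph{backward limit} of $g(t)$ is a smooth pointed limit of flows $(M,g(t_k+t),x_k)$ with $t_k\to-\infty$, taken without rescaling. The solution is of \emph{type II} if $|t|\max_M|\Rm|$ is unbounded as $t\to-\infty$. Two solutions are \emph{homothetic} if they differ by a diffeomorphism, a parabolic rescaling and a translation in time.
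\end{defn}

The following compact four-dimensional examples are the closest to ours.
\begin{enumerate}[i.]
\item {\bf Self-similar solutions.}\\
These come from positive Einstein metrics and shrinking solitons. Positive Einstein metrics were recently found on infinitely many four-manifolds \cite{BL,CS,LS,Oz}. Einstein metrics obey the Hitchin--Thorpe inequality $2\chi\ge3|\sigma|$, so there are none on $p\,\CP\,\#\,q\,\CPb$ when $q>5p+4$.
\item {\bf Solutions emerging from orbifolds.}\\
Brendle and Kapouleas \cite{BK} obtained one from a flat orbifold. Deruelle and Ozuch \cite{DO} obtained families from spherical orbifolds, with the topology of $\#_k(S^2\times S^2)$ or $\CP\#\CP$.
\item {\bf Products of two King--Rosenau solutions.}\\
For very negative $t$, such a solution on $S^2\times S^2$ is close to a flat two-torus times a rectangle of size comparable to $|t|$. Along each side of the rectangle, one circle of the torus is closed off by a cigar.
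\end{enumerate}

We will replace the rectangle in the last example by other polygons, and prove:

\begin{thm}\label{thm-main}
Let $M$ be a connected sum of one or more copies of $\CP$, $\CPb$ and $S^2\times S^2$. Then $M$ carries uncountably many pairwise non-homothetic, non-static ancient solutions of \eqref{eq-rf}. Each is invariant under a two-torus $T$, is of type II, has bounded curvature as $t\to-\infty$, and has a flat cylinder $\R^2\times T$ as a backward limit.
\end{thm}

This gives the following topological classification.

\begin{thm}\label{thm-class}
A closed simply connected smooth four-manifold is homeomorphic to a manifold carrying a non-static ancient Ricci flow if and only if it is not spin or its signature is zero.
\end{thm}

There are also conclusions in the smooth category.

\begin{cor}\label{cor-smooth}
Let $M$ be a closed simply connected smooth four-manifold.
\begin{enumerate}[\rm(a)]
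\item If $M$ is not spin or has zero signature, then $M\,\#\,k(S^2\times S^2)$ carries a non-static ancient Ricci flow for all large $k$.
\item If $M$ is symplectic, then it carries a non-static ancient Ricci flow if and only if it is diffeomorphic to a rational surface.
\end{enumerate}
\end{cor}

\begin{rem}
Up to homeomorphism, then, the Lichnerowicz obstruction to $R>0$ is the only obstruction. The corresponding statement for metrics of positive Ricci curvature is due to Sha and Yang \cite{SY}. To our knowledge, no ancient solution was previously known on a closed four-manifold with $2\chi<3|\sigma|$, such as $\#_k\CP$ for $k\ge5$ or $\CP\#k\,\CPb$ for $k\ge10$. We do not treat nontrivial fundamental groups or general exotic smooth structures, and we do not classify the flows on a given manifold.
\end{rem}

\begin{rem}
Placing solitons along the faces of a receding polytope is an idea used for mean curvature flow by Bourni, Langford and Tinaglia \cite{BLT}. Ricci flows with cigar edges appear in \cite{La,BBLL}. For related steady K\"ahler solitons see \cite{BM,CD,Sc,CCL}; our treatment of the Monge--Amp\`ere equation follows the general scheme of \cite{Y,CD,Sc}. Lemma \ref{lem-kahler} is a case of the linear stability of steady K\"ahler solitons studied in \cite{NO,LT}, and we include a short proof. The main point of our construction is that the solitons at different corners need not be K\"ahler for a common complex structure, or even a common orientation. This resembles the folding of polytopes in toric origami \cite{CGP}.
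\end{rem}

The paper is organized in four steps.
\begin{enumerate}[i.]
\item Section \ref{sec-corner} constructs the steady K\"ahler solitons that will sit at the corners of the polygon, with exponential control at infinity.
\item Section \ref{sec-stab} shows that on these solitons, invariant solutions of the linearized flow grow more slowly than any exponential.
\item Section \ref{sec-glue} assembles an ancient solution from any polygon that satisfies an elementary condition.
\item Section \ref{sec-top} finds such a polygon for each connected sum, and proves the results stated above.
\end{enumerate}

\subsection{Change of variables}

Let $\ft$ be a Euclidean plane, $\Lambda\subset\ft$ a lattice, and $T=\ft/2\pi\Lambda$, with orthonormal coordinates $\theta_1,\theta_2$. Suppose that the sides of a convex polygon $P$, possibly unbounded, are labelled by primitive vectors of $\Lambda$, and that adjacent labels form a basis of $\Lambda$. Over each side, collapse the circle generated by its label. This turns $P\times T$ into a smooth four-manifold, in which $\sqrt\ell$ is the radial coordinate normal to a side with affine equation $\ell=0$. If $P$ is compact with labels $v_1,\dots,v_m$, we call this manifold $M(v_1,\dots,v_m)$. It depends only on the cyclic sequence $\pm v_j$ \cite{OR}.

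A function $u(q)$ with $D^2u>0$ on an open subset of $\ft$ defines the K\"ahler metric
\begin{equation}\label{eq-toric}
u_{ab}\,dq_a\,dq_b+u^{ab}\,d\theta_a\,d\theta_b=\psi_{ab}\,(dx_a\,dx_b+d\theta_a\,d\theta_b).
\end{equation}
Here $x=\nabla u$, the function $\psi(x)$ is the Legendre transform of $u$, and $x+i\theta$ are holomorphic coordinates. Write $H\varphi=\nabla^2\varphi+\nabla^2\varphi(J\cdot,J\cdot)$; this depends only on the complex structure. For invariant functions,
$$H\varphi=\varphi_{ab}\,(dx_a\,dx_b+d\theta_a\,d\theta_b),\qquad \Delta\varphi=\psi^{ab}\varphi_{ab},$$
and $\Ric=-\frac12H\log\det\psi_{ab}$. Given $X\in\ft$, the function $f=X\cdot\nabla\psi=\la X,q\ra$ has the real holomorphic gradient $X\cdot\partial_x$, and therefore
\begin{equation}\label{eq-F}
\Ric-\nabla^2f=-\tfrac12HF,\qquad F:=\log\det\psi_{ab}+X\cdot\nabla\psi-X\cdot x .
\end{equation}

It will be convenient to let the domain move in time. A \emph{space-time} is a manifold with a time function $t$, a metric $g$ on the level sets of $t$, and a vector field $\bt$ with $\bt(t)=1$. It is a Ricci flow if $L_{\bt}g=-2\Ric$; following the integral curves of $\bt$ one recovers \eqref{eq-rf}. A steady soliton $\Ric=\nabla^2f$ gives a Ricci flow with $g$ independent of $t$ and $\bt=\partial_t-\nabla f$.

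We write $A=O(\phi)$ if $A$ and \emph{each of its derivatives}, in space and along $\bt$, is bounded by a constant times $\phi$. A complete metric has \emph{bounded geometry} if $\Rm=O(1)$ and its injectivity radius has a positive lower bound. The letters $c,C$ denote positive constants that may change from line to line.

Two of our three building blocks are explicit. The \emph{flat model} is $|dp|^2+|d\theta|^2$ on $\R^2\times T$, with $\bt=\partial_t$. Next, let $w\in\R^2$ and a primitive vector $v\in\Lambda$ have the same length, and set
$$\ell=\la p,w\ra-2t,\qquad z=e^{-2\ell/|w|^2}.$$
The \emph{edge model} of $(w,v)$ lies over the half-plane $\{\ell\ge0\}$, with label $v$, and is given by
\begin{equation}\label{eq-edge}
g=|dp|^2+|d\theta|^2+\frac z{1-z}\,\frac{\la dp,w\ra^2}{|w|^2}-z\,\frac{\la d\theta,v\ra^2}{|v|^2},\qquad
\bt=\partial_t+\frac{2z}{|w|^2}\,w\cdot\partial_p .
\end{equation}
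The substitution $\ell=|w|^2\log\cosh(r/|w|)$ shows that $g$ is locally the product of a flat plane with the cigar $dr^2+|w|^2\tanh^2(r/|w|)\,d\vartheta^2$. The cigar has soliton potential $f=2\ell/|w|^2$ and scalar curvature $4z/|w|^2$. In the coordinates $q=p-2tw/|w|^2$ we have $\bt=\partial_t-\nabla f$, so \eqref{eq-edge} is a Ricci flow. It has bounded geometry, $dp=O(1)$, and
\begin{equation}\label{eq-edgeflat}
\text{edge model}=\text{flat model}+O(e^{-c\ell})\qquad\text{on }\{\ell\ge1\}.
\end{equation}
Statements of this kind always refer to both $g$ and $\bt$.

\section{The corner solitons}\label{sec-corner}

In this section we identify $\R^2$ with $\ft$. Fix a basis $w_0,\nu$ of $\Lambda$ and an integer $N\ge1$, and set
$$w_i=w_0+i\nu,\qquad \ell_i(q)=\la q,w_i\ra-i(N-i)\qquad(0\le i\le N).$$
Let $Q=\{q:\ell_i(q)\ge0\text{ for all }i\}$. The sequence $i\mapsto\ell_i(q)$ has second difference $2$, so $Q$ has $N+1$ sides, in the order $0,\dots,N$. Label them by the $w_i$, and let $Y$ be the resulting manifold. It is $\mathbb C^2$ if $N=1$, and the minimal resolution of the $A_{N-1}$ singularity otherwise. The function $\rho=\ell_0+\ell_N$ is nonnegative and proper on $Y$, and
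\begin{equation}\label{eq-ell}
\ell_i=(1-\tfrac iN)\,\ell_0+\tfrac iN\,\ell_N-i(N-i).
\end{equation}
Since the $w_i$ are collinear, there is a vector $X\in\ft$ with $\la X,w_i\ra=2$ for all $i$.

\begin{thm}\label{thm-corner}
On $Y$ there is a $T$-invariant steady K\"ahler soliton, $\Ric=\nabla^2f$, with bounded geometry, with $\nabla f=O(1)$, and with $J\nabla f$ generated by $T$. Write its Ricci flow in the coordinates $p=q+tX$. For some $r_0$, this flow differs
\begin{enumerate}[\rm(a)]
\item from the edge model of $(w_0,w_0)$ by $O(e^{-c\ell_N})$ on $\{\ell_N\ge r_0\}$;
\item from the edge model of $(w_N,w_N)$ by $O(e^{-c\ell_0})$ on $\{\ell_0\ge r_0\}$.
\end{enumerate}
\end{thm}

We call this flow the \emph{corner model}. To find it, we superpose $N+1$ cigars. Put
$$z_i=e^{-2\ell_i/|w_i|^2},\qquad b_i=1-z_i,\qquad n_i=w_i/|w_i|,$$
and define
$$u(q)=\tfrac12|q|^2+\sum_i\kappa_i(\ell_i),\qquad \kappa_i'(\ell)=\tfrac12\log\bigl(1-e^{-2\ell/|w_i|^2}\bigr).$$
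Then
\begin{equation}\label{eq-hess}
D^2u=I+\sum_i\frac{z_i}{b_i}\,n_i\otimes n_i .
\end{equation}
Let $g_0$ be the metric \eqref{eq-toric} of $u$. Let $Z=X\cdot\partial_x$ be the $g_0$-gradient of $\la X,q\ra$, and let $F$ be as in \eqref{eq-F}.

\begin{lem}\label{lem-g0}
The metric $g_0$ extends to a smooth K\"ahler metric of bounded geometry on $Y$, with $dq=O(1)$ and $Z=O(1)$. The space-time $(g_0,\partial_t-Z)$ satisfies {\rm(a)} and {\rm(b)}. Moreover,
$$F\ge0\qquad\text{and}\qquad F=O(e^{-c\rho}).$$
\end{lem}

\begin{proof}
Let $D=\det D^2u\cdot\prod_ib_i$, and let $s_{ik}\in(0,1]$ be the squared sine of the angle between $w_i$ and $w_k$. By \eqref{eq-hess},
\begin{equation}\label{eq-D}
D=\prod_jb_j+\sum_iz_i\prod_{j\ne i}b_j+\sum_{i<k}s_{ik}\,z_iz_k\prod_{j\ne i,k}b_j .
\end{equation}
At most two of the $b_j$ vanish at any point, so $D$ is smooth and positive on $Q$. Also, $u-\frac12\sum\ell_i\log\ell_i$ is smooth on $Q$. These two properties are the Guillemin--Abreu conditions under which \eqref{eq-toric} and its complex structure extend smoothly over the sides and corners \cite[Theorem 2.8]{Ab}.

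Since $x-q=\frac12\sum_i(\log b_i)\,w_i$ and $\la X,w_i\ra=2$, we have
$$F=-\log\det D^2u-\sum_i\log b_i=-\log D .$$
Compare \eqref{eq-D} with the expansion of $1=\prod_j(b_j+z_j)$. The difference $1-D$ is a sum of nonnegative terms, each containing a factor $z_iz_k$ with $i\ne k$. By \eqref{eq-ell}, $\ell_i+\ell_k\ge\rho/N-C$. Hence $F\ge0$, and $F$ and all its $q$-derivatives decay like $e^{-c\rho}$.

On $\{\ell_N\ge r_0\}$ write $D^2u=A+B$, with $A=I+(z_0/b_0)\,n_0\otimes n_0$. By \eqref{eq-ell}, $B$ and all its $q$-derivatives decay like $e^{-c\ell_N}$. The matrix $A$ defines the edge metric $g_e$ of $(w_0,w_0)$, and $A^{-1}=I-z_0\,n_0\otimes n_0$ is smooth up to the boundary. Put $K=B(I+A^{-1}B)^{-1}$, so that $(A+B)^{-1}=A^{-1}-A^{-1}KA^{-1}$. With $\eta=A^{-1}d\theta$ and $Z_e=(A^{-1}X)\cdot\partial_q$, we get
$$g_0-g_e=B(dq,dq)-K(\eta,\eta),\qquad Z-Z_e=-\sum_a(KA^{-1}X)_a\,\nabla^{g_e}q_a .$$
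The forms $\eta_a$ are obtained from $dq_a$ by applying the complex structure of $g_e$, up to sign, so they are $O(1)$ on the edge model. Both differences are therefore $O(e^{-c\ell_N})$. In the coordinates $p=q+tX$, the field $\partial_t-Z_e$ becomes
$$\partial_t+(X-A^{-1}X)\cdot\partial_p=\partial_t+\frac{2z_0}{|w_0|^2}\,w_0\cdot\partial_p,$$
which agrees with \eqref{eq-edge}. This proves (a), and (b) is symmetric. The two regions cover the complement of a compact set, so the remaining assertions follow.
\end{proof}

We next construct a barrier for the operator $L_0=\Delta_{g_0}+Z$.

\begin{lem}\label{lem-barrier}
There are $\epsilon>0$ and a smooth invariant function $\Phi>0$ with $\Phi=O(e^{-\epsilon\rho})$ and $L_0\Phi\le-F$.
\end{lem}

\begin{proof}
We have $\rho=y\cdot\nabla\psi$, where $y=w_0+w_N$. Applying $y\cdot\partial_x$ to the definition of $F$ gives
$$L_0\rho=\la X,y\ra+\la\nabla\rho,\nabla F\ra=4+O(e^{-c\rho}).$$
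Choose $\rho_0$ so that $L_0\rho\ge3$ on $\{\rho\ge\rho_0\}$. Choose $\epsilon$ so that $\epsilon|\nabla\rho|^2\le1$ and $F\le CE$, where $E=e^{-\epsilon\rho}$. Then $L_0E\le-2\epsilon E$ on $\{\rho\ge\rho_0\}$.

Let $\gamma$ be smooth, concave and nondecreasing, with $\gamma(s)=s$ for $s\le e^{-\epsilon(\rho_0+1)}$ and $\gamma$ constant for $s\ge e^{-\epsilon\rho_0}$. Then $L_0\gamma(E)\le0$ everywhere, and $L_0\gamma(E)\le-2\epsilon E$ on $\{\rho\ge\rho_0+1\}$. By solving a Dirichlet problem on a larger sublevel set of $\rho$ and cutting off, we find a compactly supported invariant $\zeta\ge0$ with $L_0\zeta=-1$ on $\{\rho\le\rho_0+1\}$. For small $\eta>0$ we have $L_0(\gamma(E)+\eta\zeta)\le-cE$ on all of $Y$. Take for $\Phi$ a large multiple of $\gamma(E)+\eta\zeta$.
\end{proof}

Call an invariant function $\varphi$ \emph{admissible} if $\varphi=O(1)$ and $g_\varphi:=g_0+H\varphi\ge c\,g_0$ for some $c>0$. For $0<\delta\le1$ and $0\le s\le1$, consider the equation
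\begin{equation}\label{eq-ma}
\log\frac{\det g_\varphi}{\det g_0}+Z\varphi+sF=\delta\varphi .
\end{equation}
In the rest of this section, determinants and traces are those of Hermitian $2\times2$ matrices.

\begin{lem}\label{lem-apriori}
Every admissible solution of \eqref{eq-ma} satisfies
$$0\le\varphi\le\Phi,\qquad C^{-1}g_0\le g_\varphi\le Cg_0,\qquad|\nabla^k\varphi|\le C_k,$$
with constants independent of $\delta$ and $s$.
\end{lem}

\begin{proof}
We use the Omori--Yau maximum principle, which holds because $g_0$ has bounded geometry. Evaluate \eqref{eq-ma} along a sequence of approximate minima of $\varphi$. Since $F\ge0$, we obtain $\delta\inf\varphi\ge0$. Next, the concavity of $\log\det$ gives $L_0\varphi\ge\delta\varphi-F$. Hence $L_0(\varphi-\Phi)\ge\delta(\varphi-\Phi)$, and so $\varphi\le\Phi$.

The field $Z$ is complete, and $Z(Z\varphi)=H\varphi(Z,Z)\ge-g_0(Z,Z)\ge-C$. Taylor's formula along its integral curves, with steps $\pm1$, gives $|Z\varphi|\le C$. By \eqref{eq-ma}, the ratio $V=\det g_\varphi/\det g_0$ lies between two positive constants.

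Set $\lambda=\tr_{g_0}g_\varphi$ and $\lambda'=\tr_{g_\varphi}g_0$. Then $\lambda=V\lambda'$ and $\lambda\ge2\sqrt V\ge c$. The Aubin--Yau inequality \cite{Y} states that
$$\Delta_{g_\varphi}\log\lambda\ge\lambda^{-1}\Delta_{g_0}\log V-C(\lambda^{-1}+\lambda'),$$
where $C$ depends only on a curvature bound for $g_0$. As $Z$ is holomorphic, $H(Z\varphi)=L_ZH\varphi$. Taking the trace and using that $L_Zg_0$ is bounded, we get $|\Delta_{g_0}(Z\varphi)-Z\lambda|\le C\lambda$. Together with \eqref{eq-ma} and $\Delta_{g_0}\varphi=\lambda-2$, this gives $\Delta_{g_0}\log V\ge-Z\lambda-C\lambda$. Therefore
$$(\Delta_{g_\varphi}+Z)\log\lambda\ge-C-C\lambda' .$$
On the other hand, $(\Delta_{g_\varphi}+Z)\varphi=2-\lambda'+Z\varphi$. For a large constant $A$ it follows that
$$(\Delta_{g_\varphi}+Z)(\log\lambda-A\varphi)\ge\lambda'-C .$$
Thus $\lambda'$, and hence $\lambda$, is bounded at approximate maxima of $\log\lambda-A\varphi$. We conclude that $\lambda\le C$ everywhere, and that $g_\varphi$ is uniformly equivalent to $g_0$.

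The higher estimates are local, and we work in holomorphic charts of uniform size. The bound on $\Delta_{g_0}\varphi$ bounds $\varphi$ in $C^{1,\alpha}$. By \eqref{eq-ma}, $V$ is then bounded in $C^\alpha$. A bounded plurisubharmonic $C^2$ function with bounded Laplacian, whose Monge--Amp\`ere determinant is positive and H\"older continuous, satisfies an interior $C^{2,\alpha'}$ estimate in terms of these data \cite{W}. We apply this to local potentials of $g_\varphi$. Differentiating \eqref{eq-ma} and using Schauder estimates then bounds all derivatives.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-corner}]
Fix $\delta$, and consider the set of $s\in[0,1]$ for which \eqref{eq-ma} has an admissible solution. It contains $0$, and it is closed by Lemma \ref{lem-apriori}. It is open because the linearization $\Delta_{g_\varphi}+Z-\delta$ is an isomorphism from bounded invariant $C^{2,\alpha}$ functions to bounded invariant $C^\alpha$ functions, by the maximum principle and Schauder theory.

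So there is a solution for $s=1$. Letting $\delta\to0$ along a subsequence, we obtain an admissible solution with $s=1$, $\delta=0$ and $0\le\varphi\le\Phi$. Interpolation on unit balls gives $\varphi=O(e^{-\epsilon\rho/2})$.

The metric $g=g_\varphi$ has potential $\psi+\varphi$, and the equation says that the function $F$ of \eqref{eq-F} vanishes for this potential. Hence $\Ric=\nabla^2f$, with $f=\la X,q\ra+Z\varphi$ and $\nabla f=Z$. Since $g-g_0=O(e^{-c\rho})$, Lemma \ref{lem-g0} gives the remaining statements.
\end{proof}

\section{Linear stability}\label{sec-stab}

Let $g(t)$ be a $T$-invariant family of metrics with uniformly bounded geometry and $\partial_tg=O(1)$. Consider the Lichnerowicz heat equation
\begin{equation}\label{eq-lich}
\partial_th=\Delta_Lh:=\Delta h+2\Rm(h)-\Ric\circ\,h-h\circ\Ric,
\end{equation}
where the sign is such that $\Rm(g)=\Ric$. Let $S(t,s)$ be its solution operator on bounded continuous \emph{$T$-invariant} symmetric two-tensors, with the supremum norm $\|\cdot\|$. The maximum principle gives $\|S(t,s)\|\le e^{C(t-s)}$. On the models we can do much better.

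\begin{thm}\label{thm-stab}
On a flat, edge or corner model, for each $\delta>0$ there is a constant $C_\delta$ such that
\begin{equation}\label{eq-subexp}
\|S(t,s)\|\le C_\delta\,e^{\delta(t-s)}\qquad\text{for all }s\le t .
\end{equation}
\end{thm}

On a steady soliton, pulling back by the flow of $Z=\nabla f$ preserves norms and turns $S(t,s)$ into $e^{(t-s)\cL}$, where
$$\cL=\Delta+\nabla_Z+2\Rm .$$
This operator is symmetric with respect to $d\mu=e^f\,d\mathrm{vol}$. The K\"ahler condition enters through the next lemma.

\begin{lem}\label{lem-kahler}
On a corner soliton, every compactly supported invariant symmetric two-tensor $h$ satisfies
$$\int|\nabla h|^2\,d\mu\ge2\int\la\Rm(h),h\ra\,d\mu .$$
\end{lem}

\begin{proof}
Regard $h$ and $k=h\circ J$ as vector-valued one-forms, with components $h_j$ and $k_j$ in an orthonormal frame $e_j$. Put
$$A_{ij}=(\nabla_{e_i}h)(e_j),\qquad B_{ij}=(\nabla_{Je_i}h)(Je_j).$$
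The map $A\mapsto B$ is an orthogonal involution which commutes with transposing $i$ and $j$. The inequality $\la A-B,(A-B)^{\mathsf T}\ra\le|A-B|^2$ therefore reads
$$|A|^2\ge\la A,B\ra+\la A,A^{\mathsf T}\ra-\la A,B^{\mathsf T}\ra .$$
Replace $e_j$ by $Je_j$ in the last term. Summing over repeated indices, we obtain
\begin{equation}\label{eq-three}
|\nabla h|^2\ge\la\nabla_{e_i}h,\nabla_{Je_i}k\ra+\la\nabla_ih_j,\nabla_jh_i\ra+\la\nabla_ik_j,\nabla_jk_i\ra .
\end{equation}

The integral of the first term on the right is
$$-\int\la h,\nabla^2_{e_i,Je_i}k+\nabla_{JZ}k\ra\,d\mu .$$
Acting on tensors, $\nabla^2_{e_i,Je_i}=\frac12R(e_i,Je_i)$ is the derivation induced by $-J\circ\Ric$. The operator $\nabla_{JZ}-L_{JZ}$ is the derivation induced by $\nabla(JZ)=J\circ\Ric$. These cancel, and $L_{JZ}k=0$ by invariance. So this integral vanishes.

For any compactly supported vector-valued one-form $\alpha$, two integrations by parts and $\Ric=\nabla^2f$ give
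$$\int\la\nabla_i\alpha_j,\nabla_j\alpha_i\ra\,d\mu=\int\Bigl(|\nabla_i\alpha_i+\alpha(Z)|^2-\la R(e_i,e_j)\alpha_i,\alpha_j\ra\Bigr)\,d\mu .$$
For $\alpha=h$ we have $-\la R(e_i,e_j)\alpha_i,\alpha_j\ra=\la\Rm(h),h\ra$. For $\alpha=k$ we get the same value, because $R(Je_i,Je_j)=R(e_i,e_j)$. Integrating \eqref{eq-three} proves the lemma.
\end{proof}

The weight $e^f$ is unbounded, so Lemma \ref{lem-kahler} does not directly control the supremum norm. It does give a local bound. On an edge model we write $\rho=\ell$; on a corner model, $\rho=\ell_0+\ell_N$ as before.

\begin{lem}\label{lem-local}
On an edge or corner model, let $\chi$ be a continuous function of $\rho$, with values in $[0,1]$, which vanishes for large $\rho$. Then $\|\chi\,e^{t\cL}\chi\|\le C(\chi)$ for all $t\ge0$.
\end{lem}

\begin{proof}
Let $\|h_0\|\le1$ and $h(t)=e^{t\cL}(\chi h_0)$. On an edge we compare with the scalar curvature, as in \cite{AC}. Only the cigar factor is curved, so $2\la\Rm(h),h\ra\le R|h|^2$. Hence $(\partial_t-\Delta-Z-R)|h|\le0$ weakly. On the cigar, $(\Delta+Z+R)R=0$, and $R$ has a positive lower bound on the support of $\chi$. The maximum principle gives $|h(t)|\le CR\le C$.

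On a corner, $\chi$ has compact support. Approximate $h$ by the Dirichlet solutions on an exhaustion by invariant domains. By Lemma \ref{lem-kahler}, their $L^2(\mu)$ norms do not increase. Thus $\int|h(t)|^2\,d\mu\le C$ for all $t$. Interior parabolic estimates bound $|h(t)|$ on the support of $\chi$ for $t\ge1$, and the maximum principle does so for $t\le1$.
\end{proof}

The estimate \eqref{eq-subexp} passes to nearby flows on time intervals of fixed length.

\begin{lem}\label{lem-limit}
Let $(M_k,g_k(t),x_k)$, $t\in[-\tau,0]$, be families as above, with bounds independent of $k$. Suppose that they converge smoothly and equivariantly to a model satisfying \eqref{eq-subexp}. If $\|h_k\|\le1$, then
$$\limsup_{k\to\infty}|S_k(0,-\tau)h_k|(x_k)\le C_\delta\,e^{\delta\tau}.$$
\end{lem}

\begin{proof}
The solutions $S_k(t,-\tau)h_k$ are bounded by $e^{C(t+\tau)}$. By interior estimates, a subsequence converges smoothly for $t\in(-\tau,0]$ to an invariant solution on the model with the same bound. Bounded solutions are unique, so we may apply \eqref{eq-subexp} on $[-\tau+\epsilon,0]$. Now let $\epsilon\to0$.
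\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-stab}]
On the flat model, $\|S(t,s)\|\le1$. We treat the edges next and the corners last. By \eqref{eq-edgeflat} and Theorem \ref{thm-corner}, any sequence of points with $\rho\to\infty$ has a subsequence along which the flow converges to a model already treated. Only finitely many such limits occur; let $C_\delta$ be a constant that works for all of them.

Choose $\tau$ with $2C_\delta\le e^{\delta\tau}$, and put $S=e^{\tau\cL}$. By Lemma \ref{lem-limit}, $|Sh|\le e^{2\delta\tau}\|h\|$ outside some sublevel set of $\rho$. Take $\chi$ as in Lemma \ref{lem-local} and equal to $1$ on that set. Write
$$S=A+B,\qquad A=\chi S,\qquad B=(1-\chi)S,$$
so that $\|B\|\le e^{2\delta\tau}$. Expand $(A+B)^n$, and group the words by the first and last occurrence of $A$:
$$S^n=B^n+\sum_{i+j=n-1}B^iAB^j+\sum_{i+j+r=n-2}B^i\,(\chi S^{r+1}\chi)\,S\,B^j .$$
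By Lemma \ref{lem-local}, the operators $\chi S^{r+1}\chi$ are bounded independently of $r$. Hence $\|S^n\|\le Cn^2e^{2\delta n\tau}$. Since $\delta$ is arbitrary, \eqref{eq-subexp} follows.
\end{proof}

\section{The ancient solutions}\label{sec-glue}

Let $v_1,\dots,v_m$ be a cyclic sequence in $\Lambda$ in which any two consecutive terms form a basis, and let $M=M(v_1,\dots,v_m)$.

\begin{defn}\label{def-unfold}
An \emph{unfolding} of the sequence consists of a compact convex polygon $W\subset\R^2$, with $0$ in its interior, and distinct points $w_1,\dots,w_m$ in cyclic order on $\partial W$, which include all the vertices. We require that for each side $\Sigma$ of $W$ there is a linear isometry $I_\Sigma:\R^2\to\ft$ with
$$I_\Sigma w_j=\pm v_j\qquad\text{for all }w_j\in\Sigma .$$
\end{defn}

No relation is imposed between the isometries of different sides.

\begin{thm}\label{thm-glue}
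If the sequence has an unfolding, then $M$ carries a $T$-invariant ancient Ricci flow with uniformly bounded geometry as $t\to-\infty$. Its backward limits are the flat model $\R^2\times T$, one edge model for each vertex of $W$, and one corner model for each side of $W$.
\end{thm}

We first describe the space-time. Consecutive vectors $I_\Sigma w_j$ on a side $\Sigma$ are bases of $\Lambda$, so they span triangles of equal area. They are therefore equally spaced, and form a configuration of the kind studied in Section \ref{sec-corner}. If the points on $\Sigma$ are numbered from $0$ to $N$ and $w_j$ has number $i$, put $c_j=i(N-i)$. In particular, $c_j=0$ at the vertices of $W$. Let
$$\ell_j=\la p,w_j\ra-2t-c_j,\qquad P_t=\{p:\ell_j\ge0\text{ for all }j\},$$
and let
$$P=\{p:\la p,w\ra\ge-2\text{ for all }w\in W\}.$$
The sides of $P$ correspond to the vertices of $W$. The vertices of $P$ are the points $-X_\Sigma$, where $\la X_\Sigma,\cdot\ra=2$ on $\Sigma$.

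For very negative $t$, the polygon $P_t$ is obtained from $|t|P$ by truncating its corners at a bounded scale. Near $tX_\Sigma$ it agrees with $tX_\Sigma+I_\Sigma^{-1}Q$, where $Q$ is the polygon of Section \ref{sec-corner} for the side $\Sigma$. Hence $P_t$ has $m$ sides, which we label by $v_1,\dots,v_m$. Collapsing the corresponding circles in $\{(p,t):p\in P_t\}\times T$ gives a smooth manifold $\mathcal M$. On it, $t$ is a proper submersion with fibre $M$.

To each open face $a$ of $P$ we assign a model $(g_a,\bt_a)$:
\begin{enumerate}[i.]
\item to the interior, the flat model;
\item to the side corresponding to a vertex $w_j$ of $W$, the edge model of $(w_j,v_j)$;
\item to the vertex $-X_\Sigma$, the corner model of the vectors $I_\Sigma w_j$, $w_j\in\Sigma$, with $I_\Sigma p$ in place of $p$.
\end{enumerate}
Formula \eqref{eq-edge} involves only $w$ and $\pm v$. Consequently the two edge models to which the corner in (iii) is asymptotic are exactly the models (ii) of the two adjacent sides, whatever the isometry $I_\Sigma$ is. This is why corners with unrelated complex structures can be joined.

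\begin{lem}\label{lem-approx}
There is a family $\bar g(t)$, $t\le t_0$, of invariant metrics on $M$, with uniformly bounded geometry, such that
$$\mathcal E:=\partial_t\bar g+2\Ric(\bar g)=O(e^{ct}).$$
For any $x_k\in M$ and $t_k\to-\infty$, a subsequence of $(M,\bar g(t_k+t),x_k)$ converges smoothly and equivariantly to one of the models $(g_a,\bt_a)$. Each of these models occurs.
\end{lem}

\begin{proof}
Choose a smooth partition of unity $\{\chi_a\}$ on $P$, indexed by the open faces, such that the support of $\chi_a$ is disjoint from every closed side that does not contain $a$. Evaluate $\chi_a$ at $p/|t|$. For very negative $t$, the model of $a$ is then defined on a neighbourhood of the support of $\chi_a$ in $\mathcal M$, and $\chi_a=O(1)$ there. Put
$$\bar g=\sum_a\chi_a\,g_a,\qquad\bar\bt=\sum_a\chi_a\,\bt_a .$$

Two distinct faces $a,a'$ lie on at most one common closed side. On the intersection of the supports of $\chi_a$ and $\chi_{a'}$, every other side of $|t|P$ is at distance at least $c|t|$. By Theorem \ref{thm-corner} and \eqref{eq-edgeflat}, both models differ there by $O(e^{ct})$ from the edge model of the common side, or from the flat model if there is no common side. Therefore
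\begin{equation}\label{eq-close}
(\bar g,\bar\bt)=(g_a,\bt_a)+O(e^{ct})\qquad\text{on the support of }\chi_a .
\end{equation}
Each model is an exact Ricci flow, so $L_{\bar\bt}\bar g+2\Ric(\bar g)=O(e^{ct})$. The flow of $\bar\bt$ identifies $\mathcal M$ equivariantly with the product of $M$ and a time interval. This gives the family $\bar g(t)$.

Let $p_k\in P_{t_k}$ be the point under $x_k$. After passing to a subsequence, one of three cases occurs:
\begin{itemize}
\item $p_k$ stays at bounded distance from a vertex of $|t_k|P$;
\item $p_k$ diverges from all the vertices but stays at bounded distance from one side;
\item $p_k$ diverges from the whole boundary.
\end{itemize}
By \eqref{eq-close}, Theorem \ref{thm-corner} and \eqref{eq-edgeflat}, the pair $(\bar g,\bar\bt)$ around $(x_k,t_k)$ converges to the corresponding corner, edge or flat model. Here we recentre by translations in $(p,t)$ that preserve that model. Each case is realized by a suitable choice of $p_k$.
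\end{proof}

\begin{lem}\label{lem-global}
For each $\delta>0$, the solution operator of \eqref{eq-lich} on $\bar g(t)$ satisfies $\|S(t,s)\|\le Ce^{2\delta(t-s)}$ for all sufficiently negative $s\le t$.
\end{lem}

\begin{proof}
Let $C_\delta$ be a constant in \eqref{eq-subexp} for the finitely many models $(g_a,\bt_a)$, and choose $\tau$ with $2C_\delta\le e^{\delta\tau}$. Then $\|S(t,t-\tau)\|\le e^{2\delta\tau}$ for all sufficiently negative $t$. Otherwise we would find points $x_k$, times $t_k\to-\infty$ and tensors $h_k$ contradicting Lemmas \ref{lem-approx} and \ref{lem-limit}. Iterate this bound, and use the maximum principle on the remaining interval of length less than $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-glue}]
We look for a solution $G=\bar g+h$ of the Ricci--DeTurck equation
$$\partial_tG=-2\Ric(G)+L_VG,\qquad V^k=G^{ij}\bigl(\Gamma^k_{ij}(G)-\Gamma^k_{ij}(\bar g)\bigr).$$
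In terms of $h$, it reads
\begin{equation}\label{eq-deturck}
\partial_th-\Delta_Lh=\mathcal N(h)-\mathcal E .
\end{equation}
Here $\mathcal N(h)$ is a smooth function of $(h,\nabla h,\nabla^2h)$, with uniformly controlled coefficients, which vanishes to second order at $0$.

Fix $\gamma>0$ with $\mathcal E=O(e^{2\gamma t})$, and fix $\alpha\in(0,1)$. For invariant tensors on $M\times(-\infty,t_1]$ and $j\in\{0,2\}$, define
$$\|h\|_j=\sup_{t\le t_1}e^{-\gamma t}\,\|h\|_{C^{j+\alpha,(j+\alpha)/2}(M\times[t-1,t])},$$
using the metrics $\bar g$. All constants below are independent of the sufficiently negative time $t_1$. Lemma \ref{lem-global}, with $2\delta<\gamma$, shows that
$$(\mathcal Gk)(t)=\int_{-\infty}^tS(t,s)\,k(s)\,ds$$
converges and is bounded by $Ce^{\gamma t}\|k\|_0$. It solves $(\partial_t-\Delta_L)\mathcal Gk=k$, so the Schauder estimates give
$$\|\mathcal Gk\|_2\le C\|k\|_0 .$$
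On the unit ball of $\|\cdot\|_2$ we have
$$\|\mathcal N(h)-\mathcal N(h')\|_0\le Ce^{\gamma t_1}\|h-h'\|_2,\qquad\text{and also}\qquad\|\mathcal E\|_0\le Ce^{\gamma t_1}.$$
If $t_1$ is sufficiently negative, $h\mapsto\mathcal G(\mathcal N(h)-\mathcal E)$ is thus a contraction of this ball into itself. Its fixed point solves \eqref{eq-deturck}. By parabolic regularity it is smooth, and $h=O(e^{\gamma t})$.

Pulling $G$ back by the flow of the invariant field $-V$ gives an invariant solution of \eqref{eq-rf} on $M\times(-\infty,t_1]$. Since $h$ and $V$ are $O(e^{\gamma t})$, its backward limits are those of $\bar g$.
\end{proof}

\section{The connected sums}\label{sec-top}

It remains to find sequences which have an unfolding and realize every connected sum. For $\lambda>0$ and $\epsilon\in\R$, put
$$\nu=(2\lambda,0),\qquad a_i=\bigl((2i-1)\lambda+\epsilon,\,1\bigr)=a_0+i\nu,$$
and let $\Lambda$ be the lattice generated by $a_0$ and $\nu$. Consider the cyclic sequences
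\begin{align*}
\mathsf S_k&:\quad(a_0,a_1)^{k+1},&&k\ge1,\\
\mathsf N_{s,k}&:\quad a_0,\ (a_1,a_0)^k,\ a_1,\dots,a_s,\ \nu,&&s,k\ge0,\quad s+k\ge1 .
\end{align*}
Exponents denote repetition, and the string $a_1,\dots,a_s$ is empty when $s=0$. Any two consecutive terms form a basis of $\Lambda$.

\begin{lem}\label{lem-top}
Up to orientation,
$$M(\mathsf S_k)=\#_k(S^2\times S^2),\qquad M(\mathsf N_{s,k})=k\,\CP\,\#\,(s+k)\,\CPb .$$
\end{lem}

\begin{proof}
We use the standard description of equivariant connected sums \cite{OR}. First, $M(a_0,a_1,a_0,a_1)=S^2\times S^2$. Taking the connected sum with this manifold at a corner labelled $(a_0,a_1)$ replaces that pair by $(a_0,a_1,a_0,a_1)$. This gives the formula for $\mathsf S_k$. It also reduces $\mathsf N_{s,k}$ to $\mathsf N_{s,0}$ if $s\ge1$, and to $\mathsf N_{0,1}$ if $s=0$.

The sphere $S^4\subset\mathbb C^2\oplus\R$ has as orbit space a two-sided disc with labels $a_0,\nu$. Near one of its fixed points it is the toric surface $\mathbb C^2$ with fan $(a_0,\nu)$. Since $a_{i+1}=a_i+\nu$, the fan $(a_0,a_1,\dots,a_s,\nu)$ is obtained from this one by $s$ successive complex blow-ups. Hence $M(\mathsf N_{s,0})=\#_s\CPb$.

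Finally, $\mathsf N_{0,1}$ agrees up to signs with $(a_0,a_1,-a_0,-\nu)$, which is the fan of the Hirzebruch surface $\CP\#\CPb$. The lemma now follows from the diffeomorphism
\begin{equation}\label{eq-diffeo}
\CPb\,\#\,(S^2\times S^2)\cong\CP\,\#\,2\,\CPb .\qedhere
\end{equation}
\end{proof}

\begin{lem}\label{lem-unfold}
Fix one of the sequences $\mathsf S_k$ or $\mathsf N_{s,k}$. For each sufficiently small $\epsilon$ there is a $\lambda>0$ for which it has an unfolding.
\end{lem}

\begin{proof}
Suppose first that $\epsilon=0$. Put $\alpha=\arctan\lambda$, and $\beta=\arctan((2s-1)\lambda)$ if $s\ge1$. We use four triangles in $\ft$, each with its apex at the origin:
$$
\begin{array}{c|c|c}
\text{triangle}&\text{base}&\text{apex angle}\\ \hline
A&[a_0,a_1]&2\alpha\\
B&[a_0,a_s]&\alpha+\beta\\
C&[a_s,-\nu]&\pi/2+\beta\\
C'&[\nu,a_0]&\pi/2+\alpha
\end{array}
$$
All their base angles are acute. For $A$ and $B$, this holds because the foot $(0,1)$ of the altitude is interior to the base. For $C$ and $C'$, it holds because the apex angle is obtuse.

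We cover each sequence by a cyclic chain of these triangles:
$$
\begin{array}{c|c|c}
\text{sequence}&\text{chain}&\text{sum of apex angles}\\ \hline
\mathsf S_k&A^{2k+2}&(4k+4)\alpha\\
\mathsf N_{0,k}&A^{2k},\,C',\,C'&\pi+(4k+2)\alpha\\
\mathsf N_{s,k},\ s\ge1&A^{2k},\,B,\,C,\,C'&\pi+(4k+2)\alpha+2\beta
\end{array}
$$
The base of $B$ carries all the points $a_0,\dots,a_s$, and a repeated triangle is traversed in alternating directions. Adjacent triangles then meet along radial sides that represent the same vector up to sign, and so have the same length.

In each row, the sum of the apex angles has positive derivative in $\lambda$. It is less than $2\pi$ for small $\lambda$, and greater than $2\pi$ for large $\lambda$. So it equals $2\pi$ for one value of $\lambda$. By the implicit function theorem, for each small $\epsilon$ there is a nearby $\lambda$ for which the sum is still $2\pi$ and the base angles are still acute.

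Lay congruent copies of the triangles side by side around the origin of $\R^2$, reflecting them where necessary. They close up to a star-shaped polygon $W$. Each interior angle of $W$ is the sum of two acute angles. Hence $W$ is convex, and its sides are the bases of the triangles. The congruences are the isometries $I_\Sigma$ of Definition \ref{def-unfold}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By \eqref{eq-diffeo} and its mirror image, $M$ is diffeomorphic to one of the manifolds in Lemma \ref{lem-top}, if we disregard orientation. Lemma \ref{lem-unfold} and Theorem \ref{thm-glue} give an invariant ancient solution on $M$ for each small $\epsilon$. It has bounded curvature as $t\to-\infty$. The edge models are backward limits and have $R>0$, so the solution is non-static and of type II.

Its only flat backward limit is $\R^2\times T$. Thus homothetic solutions have similar lattices $\Lambda$. In complex notation, the basis $(\nu,a_0)$ has ratio
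$$\frac{a_0}\nu=-\frac12+\frac{\epsilon+i}{2\lambda},$$
and this ratio determines $\epsilon$. A lattice has only countably many bases. Therefore uncountably many homothety classes occur.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-class}]
A non-static ancient solution has $R>0$. If the manifold is spin, its signature then vanishes by Lichnerowicz's theorem \cite{Li}. For closed simply connected four-manifolds, the spin condition and the vanishing of the signature depend only on the intersection form. This proves necessity.

Conversely, if $M$ is not spin, its intersection form is odd. It is diagonalizable over $\mathbb Z$, by the classification of indefinite forms or, in the definite case, by Donaldson's theorem \cite{D}. If $M$ is spin with zero signature, its form is a sum of hyperbolic planes. Closed simply connected smooth four-manifolds with isomorphic forms are homeomorphic \cite{F}. So $M$ is homeomorphic to $S^4$, which carries the contracting spheres, or to one of the manifolds in Theorem \ref{thm-main}.
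\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-smooth}]
By Wall's theorem \cite{Wa}, closed simply connected smooth four-manifolds with isomorphic forms become diffeomorphic after adding sufficiently many copies of $S^2\times S^2$. Part (a) follows from this, the preceding proof and Theorem \ref{thm-main}.

A closed symplectic four-manifold with a metric of positive scalar curvature is a blow-up of a rational or ruled surface \cite{Liu}. If it is simply connected, it is therefore diffeomorphic to $S^2\times S^2$ or to $\CP\#k\,\CPb$. All of these are covered by Theorem \ref{thm-main}, which proves (b).
\end{proof}

\end{document}
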